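\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The embedding dimension of circulant Johnson-Lindenstrauss transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every fixed distortion, how many rows a partial random circulant matrix with random column signs needs in order to embed $n$ points of $\R^d$. The answer has the order
$$\log n\,\bigl(\log\min\{n,d\}+\log\log n\cdot\log\log\log n\bigr).$$
We also show that the restricted isometry property of order $s$ needs, and holds with, a number of consecutive rows of order $s(\log d+\log s\cdot\log\log s)$.
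\end{abstract}

\section{Introduction}

We begin with the lemma of Johnson and Lindenstrauss \cite{JL}.

\begin{thm}
Let $\eps\in(0,\frac12)$, let $x_1,\dots,x_n\in\R^d$ and let $k\ge C\eps^{-2}\log n$, where $C$ is an absolute constant. Then some linear map $f:\R^d\to\R^k$ satisfies
\begin{equation}\label{eq:JL}
(1-\eps)\|x_i-x_j\|_2^2\le\|f(x_i)-f(x_j)\|_2^2\le(1+\eps)\|x_i-x_j\|_2^2,\qquad i,j=1,\dots,n.
\end{equation}
\end{thm}

A matrix with independent entries is a good choice for $f$, cf.\ \cite{A}, but it is slow to apply. Ailon and Chazelle \cite{AC} showed that structured matrices can be much faster. Hinrichs and Vyb\'\i ral \cite{HV} proposed to change the signs of the coordinates at random and then to apply the first $k$ rows of a random circulant matrix. This takes $O(d\log d)$ operations and $2d$ random variables. The following is known about the dimension $k$ of this construction.
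\begin{itemize}
\item The bound of \cite{HV} is $k=O(\eps^{-2}\log^3n)$. Vyb\'\i ral \cite{V} lowered it to $O(\eps^{-2}\log^2n)$.
\item Freksen and Larsen \cite{FL} proved, for small $\eps$, that $k=\Omega(\min\{\eps^{-2}\log^2n,\,d/n\})$ is necessary. This settles the case where $d$ is much larger than $n$.
\item Krahmer and Ward \cite{KW} reduced the problem to the restricted isometry property of order $s\approx\log n$. Improving on \cite{RRT}, Krahmer, Mendelson and Rauhut \cite{KMR} obtained this property with $O(\eps^{-2}s\log^2s\log^2d)$ rows. Hence $k=O(\eps^{-2}\log n\,(\log\log n)^2\log^2d)$ suffices.
\item For randomly selected rows and fixed distortion, Huang, Pang and Xu \cite{HPX} need $O(s\log^2s\log d)$ rows. See also \cite{ZC} for bounds in particular ranges of the parameters.
\end{itemize}

In this note we find the order of $k$ for all large $n$ and $d$ and every fixed $\eps$. It is
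\begin{equation}\label{eq:answer}
\log n\,\bigl(\log\min\{n,d\}+\log\log n\cdot\log\log\log n\bigr).
\end{equation}
One might expect the first term alone to be the answer. This is false: for $n\approx\exp(\sqrt d)$ one needs $k\approx\log n\log d\log\log d$.

Our bounds are explicit in $\eps$. They match in all three parameters if, for instance, $\log n$ and $1/\eps$ are at most $\exp(\sqrt{\log d})$ and $\eps\ge1/n$. When $\eps\to0$ and $\log n$ or $1/\eps$ is larger than this, a gap may remain. We describe it in Remark \ref{rem:final}.

The upper bound uses an idea of Burstein, Iosevich and Krause \cite{BIK}, developed for subsampled Fourier matrices: one entropy potential pays for the corrections of an approximation at all scales together. Treating each row only up to a relative error follows Haviv and Regev \cite{HR}. We add a block version of the correction procedure, which separates the roles of $d$ and $k$, and a Gaussian estimate which joins the scales without a logarithmic loss. The first term of the lower bound comes from translated intervals, as in \cite{FL}. The second comes from Bohr sets, which play a part similar to that of subspaces in the lower bound for Walsh matrices in \cite{BLLMR}.

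\section{Circulant matrices}

Let $k\le d$. For $a=(a_u)_{u\in\Z_d}$ let
$$M_{a,k}=(a_{t-j})_{0\le j<k,\ t\in\Z_d}$$
be the partial circulant matrix generated by $a$. The $a_u$ are either independent Bernoulli ($\pm1$) variables or independent standard normal variables. Let $D_\varkappa$ be the diagonal matrix of $d$ further independent Bernoulli variables $\varkappa_t$, and put
$$f(x)=\frac1{\sqrt k}M_{a,k}D_\varkappa x.$$
We say that $f$ \emph{embeds $n$ points with distortion $\eps$} if, for every choice of $x_1,\dots,x_n\in\R^d$, the inequalities \eqref{eq:JL} hold with probability at least $2/3$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

\begin{thm}\label{thm:main}
Let $n\ge16$, $k\le d$ and $\eps\in(0,\frac12)$.

{\rm(i)} The map $f$ embeds $n$ points with distortion $\eps$ if
$$k\ge C\eps^{-2}\log n\cdot\min\Bigl\{\log\frac n\eps,\ \log d+\log\frac{\log n}\eps\cdot\log\frac{\log\log n}\eps\Bigr\}.$$

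{\rm(ii)} If $n,d\ge C$, $\eps\ge d^{-1/5}$ and $f$ embeds $n$ points with distortion $\eps$, then
$$k\ge c\log n\,\bigl(\eps^{-2}\log\min\{n,d\}+\eps^{-1}\log\log n\cdot\log\log\log n\bigr).$$
\end{thm}

For fixed $\eps$ both bounds have the order \eqref{eq:answer}. The first entry of the minimum is essentially the bound of \cite{V}. The second entry is new.

We shall use three known results. A matrix $\Phi$ has the \emph{restricted isometry property of order $s$ and level $\delta$} if $|\|\Phi x\|_2^2-1|\le\delta$ for all unit vectors $x$ with at most $s$ nonzero coordinates.

\begin{lem}[{\cite[Theorem 3.1]{KW}}]\label{lem:KW}
Let $X\subset\R^d$ be finite and let $\Phi$ have the restricted isometry property of order $s\ge40\log(4|X|/\eta)$ and level $\eps/4$. Then, with probability at least $1-\eta$, we have $|\|\Phi D_\varkappa x\|_2^2-\|x\|_2^2|\le\eps\|x\|_2^2$ for all $x\in X$.
\end{lem}

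The next lemma contains the noncommutative Khintchine inequality \cite{Bu} and a consequence of the Hanson-Wright inequality \cite{RV}. Here $S_q$ is the Schatten class and $\|\cdot\|$ is the operator norm.

\begin{lem}\label{lem:known}
{\rm(i)} For real matrices $A_t$ and $q\ge2$,
$$\Bigl(\E\Bigl\|\sum_t\varkappa_tA_t\Bigr\|_{S_q}^q\Bigr)^{1/q}\le C\sqrt q\max\Bigl\{\Bigl\|\Bigl(\sum_tA_tA_t^T\Bigr)^{1/2}\Bigr\|_{S_q},\Bigl\|\Bigl(\sum_tA_t^TA_t\Bigr)^{1/2}\Bigr\|_{S_q}\Bigr\}.$$
{\rm(ii)} If $V$ is a fixed real matrix with $\|V\|_{S_2}^2=k$ and $0<\eps<1$, then
$$\P\bigl(|\|Va\|_2^2-k|>\eps k\bigr)\le2\exp(-c\eps^2k/\|V\|^2).$$
\end{lem}

Our main estimate concerns the set
$$T=\{x:\|x\|_2\le1,\ \|x\|_1\le\sqrt s\},$$
which contains all unit vectors with at most $s$ nonzero coordinates. We use the same letter for this set in every dimension.

\begin{thm}\label{thm:RIP}
Let $1\le s\le k\le d$ and $Q=s\bigl(\log(2d)+\log(2k)\log(2k/s)\bigr)$. Then
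$$\E\sup_{x\in T}\bigl|\|M_{a,k}x\|_2^2-k\|x\|_2^2\bigr|\le C\bigl(\sqrt{kQ}+Q\bigr).$$
\end{thm}

We prove it in the next section.

\begin{proof}[Proof of Theorem \ref{thm:main}\,{\rm(i)}]
We use the following elementary fact. If $A\ge1$, $q\in\{1,2\}$ and $L\ge C'A\log^q(2A)$, then $A\log^q(2L)/L$ is as small as we wish, provided that $C'$ is large.

Suppose that the minimum is attained by the second entry. Put $s=\lceil40\log(24n^2)\rceil$ and $L=k/s$. Then
$$Q/s=\log(2d)+\log s\log(2L)+\log^2(2L).$$
We apply the fact with $(A,q)=(\eps^{-2}\log s,1)$ and with $(A,q)=(\eps^{-2},2)$. It shows that $Q/(\eps^2k)$ is as small as we wish. By Theorem \ref{thm:RIP} and Markov's inequality, $k^{-1/2}M_{a,k}$ has the restricted isometry property of order $s$ and level $\eps/4$ with probability at least $5/6$. Now apply Lemma \ref{lem:KW} with $\eta=1/6$ to the differences $x_i-x_j$.

Suppose that the minimum is attained by the first entry, and fix a unit vector $x$. Then $M_{a,k}D_\varkappa x=Va$ with $V=\sum_t\varkappa_tx_tP_t$, where the $k\times d$ matrix $P_t$ has ones at the positions $(j,t-j)$ and zeros elsewhere. We have $\|V\|_{S_2}^2=k$. Both $\sum_tx_t^2P_tP_t^T$ and $\sum_tx_t^2P_t^TP_t$ have norm at most $1$ and trace $k$. Lemma \ref{lem:known}\,(i) with $q=3\log(kn)$ therefore gives $\|V\|^2\le C\log(kn)$ with probability at least $1-n^{-3}$. By the fact above with $A=\eps^{-2}\log n$, the quotient $\eps^2k/(\log n\log(kn))$ is as large as we wish. Lemma \ref{lem:known}\,(ii) and a union bound over the pairs of points finish the proof.
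\end{proof}

\section{Restricted isometries}

We first study a chaos with independent rows, and then reduce Theorem \ref{thm:RIP} to it.

Let $U_1,\dots,U_B$ be real $N\times N$ matrices with entries in $[-1,1]$ and with $\|U_b\|\le\sqrt N$. We write $x\in\R^{BN}$ in blocks $x_1,\dots,x_B\in\R^N$ and put, for each of the $N$ row indices $\xi$,
$$v_\xi(x)=\bigl((U_bx_b)_\xi\bigr)_{b=1}^B\in\R^B.$$
For $x\in T$ we have
\begin{equation}\label{eq:v}
\|v_\xi(x)\|_2\le\sqrt s,\qquad\sum_\xi\|v_\xi(x)\|_2^2\le N.
\end{equation}
We also put
$$\eta_j=2^{-j}\sqrt s,\qquad R=s\bigl(\log(2BN)+\log(2N)\log(2+N/s)\bigr).$$

For probability vectors $p,q$ on a finite set $\Omega$ let $\Ent(p|q)=\sum_\omega p_\omega\log(p_\omega/q_\omega)$. We write $\Ent(p)$ if $q$ is uniform. We recall the inequalities of Pinsker, Jensen and Gibbs, and the Pythagorean inequality of Csisz\'ar \cite[Theorem 2.2]{Cs}.

\begin{lem}\label{lem:ent}
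Let $\lambda>0$.

{\rm(i)} $\|p-q\|_1^2\le2\Ent(p|q)$ and $0\le\Ent(p)\le\log(|\Omega|\,\|p\|_2^2)\le\log|\Omega|$.

{\rm(ii)} $\langle G,p\rangle-\lambda\Ent(p|q)\le\lambda\log\sum_\omega q_\omega e^{G_\omega/\lambda}$ for all $G\in\R^\Omega$.

{\rm(iii)} Let $\ell$ be affine, and let $p^*$ maximise $\phi=\ell-\lambda\Ent$ on a compact convex set $K$ of probability vectors. Then $\phi(p)\le\phi(p^*)-\lambda\Ent(p|p^*)$ for all $p\in K$.
\end{lem}

The next lemma is our version of the entropic descent of \cite{BIK}.

\begin{lem}\label{lem:code}
Every $x\in T$ can be encoded by a sequence of self-delimiting binary words, numbered $0,1,2,\dots$, with the following properties. A decoder which does not depend on $x$ computes from the words $0,\dots,j$ vectors $v^j_\xi\in\R^B$ with
$$\max_\xi\|v_\xi(x)-v_\xi^j\|_2\le7\eta_j.$$
If $H_j$ is the total length of the words $0,\dots,j$, then $\sum_j\eta_j^2H_j\le CR$.
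\end{lem}

\begin{proof}
The numbers $\alpha_b=\|x_b\|_1/\sqrt s+\|x_b\|_2^2$ have sum at most $2$. For $i\ge0$ let
$$I_i=\{b:2^{-i}<\alpha_b\le2^{1-i}\},\qquad B_i=|I_i|,\qquad\text{so that}\quad\sum_i2^{-i}B_i\le2.$$
For $b\in I_i$ the vector $y_b=x_b/(2^{1-i}\sqrt s)$ satisfies $\|y_b\|_1\le1$ and $\|y_b\|_2^2\le2^{i-1}/s$. Write $y_b=p_b^+-p_b^-$, where $p_b^\pm$ is the positive or negative part of $y_b$ with $(1-\|y_b\|_1)/(2N)$ added to each coordinate. Then $p_b=(p_b^+,p_b^-)$ is a probability vector on $2N$ points. By Lemma \ref{lem:ent}\,(i), $\Ent(p_b)\le\log(2+4N\|y_b\|_2^2)$, and so
$$\Ent(p_b)\le\kappa_i:=\min\{\log(2N),\ i+1+\log(2+N/s)\}.$$

We treat each nonempty class $I_i$ separately. For a tuple $q=(q_b)_{b\in I_i}$ of such probability vectors let
$$V_\xi(q)=\bigl((U_b(q_b^+-q_b^-))_\xi\bigr)_{b\in I_i}\in\R^{B_i}.$$
We maintain a compact convex set $K$ of tuples which contains $p=(p_b)_{b\in I_i}$. At first it consists of all tuples. The current guess $q$ is the minimiser of $\sum_b\Ent(q_b)$ on $K$.

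The class takes part in every stage $j$ with $2j\ge i$, and $K$ is carried over from one stage to the next. At stage $j$ put $\delta=(2^i4^{-j}B_i)^{1/2}$. As long as some $\xi$ has $\|V_\xi(p)-V_\xi(q)\|_2>2\delta$, we make a \emph{correction}. We choose $\omega$ in a fixed $\frac12$-net of the unit sphere of $\R^{B_i}$, of size at most $5^{B_i}$, such that
$$\langle\omega,V_\xi(p)-V_\xi(q)\rangle\ge\delta.$$
We record $(\xi,\omega)$ and intersect $K$ with the half-space $\{q':\langle\omega,V_\xi(q')-V_\xi(q)\rangle\ge\delta\}$. The new guess $q'$ satisfies
$$\delta^2\le\sum_b\|q'_b-q_b\|_1^2\le2\sum_b\Ent(q'_b|q_b)\le2\sum_b\bigl(\Ent(q'_b)-\Ent(q_b)\bigr).$$
The last step is Lemma \ref{lem:ent}\,(iii), where a tuple divided by $B_i$ is regarded as one probability vector. Since $p\in K$, the entropy of the guess never exceeds $B_i\kappa_i$. Hence every stage ends, and the numbers $m_{ij}$ of corrections in class $i$ at stage $j$ satisfy
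\begin{equation}\label{eq:budget}
\sum_j4^{-j}m_{ij}\le2^{1-i}\kappa_i.
\end{equation}

At the end of stage $j$ we let $v^j_\xi$ equal $2^{1-i}\sqrt s\,V_\xi(q)$ on each class $I_i$ with $i\le2j$, and zero elsewhere. Then
$$\|v_\xi(x)-v^j_\xi\|_2^2\le\sum_{i\le2j}4^{1-i}s\cdot4\cdot2^i4^{-j}B_i+\sum_{i>2j}4^{1-i}sB_i\le40\eta_j^2.$$

The $j$-th word lists the members of $I_{2j-1}$ and $I_{2j}$ (with $I_{-1}=\emptyset$), and then the corrections of stage $j$, class by class, with end markers. The decoder repeats these corrections. The length of the word is at most
$$C\Bigl(j+1+(B_{2j-1}+B_{2j})\log(2B)+\sum_im_{ij}\bigl(B_i+\log(2N)\bigr)\Bigr).$$
By geometric summation and \eqref{eq:budget},
$$\sum_j4^{-j}H_j\le C\Bigl(\log(2B)+\sum_i2^{-i}\kappa_iB_i+\log(2N)\sum_i2^{-i}\kappa_i\Bigr)\le CR/s.$$
Here we used the first bound on $\kappa_i$ in the first sum and the second bound in the second sum.
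\end{proof}

Let $g_\xi$ be independent standard Gaussian vectors in $\R^B$. A \emph{step} consists of a set $E$ of row indices (possibly empty), a vector $u\in\R^E$, centres $y_\xi\in\R^B$ for $\xi\in E$, and a radius $\theta>0$. A \emph{path} is a finite sequence
$$P=(E_l,u_l,y_l,\theta_l)_{l=1}^m$$
of steps with pairwise disjoint sets $E_l$. We write $P_l$ for its first $l$ steps. A vector $x$ \emph{fits} $P$ if $\|x\|_1\le\sqrt s$ and $\|v_\xi(x)-y_{l,\xi}\|_2\le\theta_l$ for all $l$ and all $\xi\in E_l$.

\begin{lem}\label{lem:merge}
Let $\mathcal P$ be a countable family of paths which contains their nonempty initial segments, and let $h:\mathcal P\to[0,\infty)$ satisfy $\sum_Pe^{-h(P)}\le1$. Let $W,\tau>0$. With probability at least $1-e^{-\tau}$, every $P\in\mathcal P$ with $\sum_l\|u_l\|_2^2\le W^2$ and every $x$ which fits $P$ satisfy
$$\sum_l\sum_{\xi\in E_l}u_{l,\xi}\langle g_\xi,v_\xi(x)-y_{l,\xi}\rangle\le\sqrt2\,W\Bigl(\sqrt{s\log(2BN)}+\Bigl(\sum_l\theta_l^2(h(P_l)+\tau)\Bigr)^{1/2}\Bigr).$$
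\end{lem}

\begin{proof}
Write $x=\sqrt s(p^+-p^-)$ with a probability vector $p$ on $2BN$ points. Let $\ell_l(p)$ be the $l$-th inner sum on the left. The set $K_P$ of all $p$ for which $x$ fits $P$ is compact and convex. We may discard the paths for which it is empty. For a fixed $\lambda>0$ put
$$F(P)=\max_{p\in K_P}\Bigl(\sum_l\ell_l(p)-\lambda\Ent(p)\Bigr),\qquad F(\emptyset)=0.$$
Let $P$ have $m$ steps and let $p^*$ be the maximiser for $P_{m-1}$. Lemma \ref{lem:ent}\,(iii) gives
$$F(P)-F(P_{m-1})\le Z:=\sup_{p\in K_P}\bigl(\ell_m(p)-\lambda\Ent(p|p^*)\bigr).$$

We condition on the $g_\xi$ with $\xi\notin E_m$. This fixes $p^*$. We have $\ell_m(p)=\langle G,p\rangle-G_0$, where $G_0$ and all $G_\omega$ are centred Gaussian variables and $\E G_\omega^2\le s\|u_m\|_2^2$. By Lemma \ref{lem:ent}\,(ii) and Jensen's inequality,
$$\E Z\le\frac{s\|u_m\|_2^2}{2\lambda}.$$
By the definition of $K_P$, the function $Z$ of $(g_\xi)_{\xi\in E_m}$ has Lipschitz constant at most $\theta_m\|u_m\|_2$. Gaussian concentration shows that, outside an event of probability $e^{-h(P)-\tau}$,
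$$F(P)-F(P_{m-1})\le\frac{s\|u_m\|_2^2}{2\lambda}+\theta_m\|u_m\|_2\sqrt{2(h(P)+\tau)}.$$

We take a union bound over $\mathcal P$ and sum along a path. The left side in the lemma is at most $F(P)+\lambda\log(2BN)$. The Cauchy-Schwarz inequality and the choice $\lambda=W\sqrt{s/(2\log(2BN))}$ give the claim.
\end{proof}

If the paths are decoded from nonempty binary strings by a fixed rule, we may take for $h(P)$ twice the length of the shortest description of $P$. Indeed, $\sum_{m\ge1}2^me^{-2m}<1$.

For $v=(v_\xi)$ let $\Gamma v=(\langle g_\xi,v_\xi\rangle)_\xi\in\R^N$. Define $\Gamma'$ in the same way from independent copies $g'_\xi$.

\begin{lem}\label{lem:chaos}
Let $v(x)$ and $v'(x')$ be defined by two families of matrices $U_b$ and $U_b'$ as above. Then
$$\E\sup_{x,x'\in T}|\langle\Gamma v(x),\Gamma'v'(x')\rangle|\le C(\sqrt{NR}+R).$$
\end{lem}

\begin{proof}
It suffices to treat $v'=v$ and $x'=x$. To see this, apply that case to the $2B$ matrices $U_b,U'_b$ and the vector $(x,x')/2\in T$. Then take the conditional expectation given the first $B$ coordinates of each $g_\xi$ and the last $B$ coordinates of each $g'_\xi$.

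Let $x\in T$ and $v=v(x)$, and let $v^j$ be as in Lemma \ref{lem:code}. Let $E_l$ be the set of those $\xi$ for which $l$ is the least index with $\|v^l_\xi\|_2>8\eta_l$. This set is determined by the words $0,\dots,l$. By \eqref{eq:v}, $E_0$ is empty. For $\xi\in E_l$ we have $\eta_l\le\|v_\xi\|_2\le30\eta_l$, and $v_\xi=0$ if $\xi$ lies in no $E_l$. In particular,
\begin{equation}\label{eq:levels}
\sum_l\eta_l^2|E_l|\le N.
\end{equation}
Put $y^0=0$. For $i\ge1$ put $y^i_\xi=v^{l+i}_\xi$ if $\xi\in E_l$, and $y^i_\xi=0$ if $\xi$ lies in no $E_l$. The residuals $r^i=v-y^i$ vanish outside $\bigcup_lE_l$, and
$$\|r^i_\xi\|_2\le30\eta_{l+i},\qquad\xi\in E_l,\ i\ge0.$$
Fix $\tau\ge1$ and put $R_\tau=R+s\tau$.

\emph{Step 1.} With probability at least $1-2e^{-\tau}$,
\begin{equation}\label{eq:step1}
\|\Gamma r^i\|_2\le C\bigl(2^{-i}\sqrt N+\sqrt{R_\tau}\bigr)\qquad\text{for all }x\in T,\ i\ge0.
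\end{equation}

Fix $i$. Consider all paths, arising from some $x\in T$, whose $l$-th step is
$$(E_l,\ \rho_l\omega_l,\ y^i|_{E_l},\ 30\eta_{l+i}).$$
Here $\rho_l\in[0,1]$ is a multiple of $2^{-l}$, and $\omega_l$ belongs to a fixed $\frac12$-net of the unit sphere of $\R^{E_l}$, of size at most $5^{|E_l|}$. If $E_l$ is empty, $\omega_l$ is the empty vector. The vector $x$ fits its own paths. The first $l$ steps are described by at most $C(H_{l+i}+l^2+\sum_{m\le l}|E_m|)$ bits. Lemma \ref{lem:code} and \eqref{eq:levels} give
$$\sum_l\eta_{l+i}^2\bigl(h(P_l)+\tau+i\bigr)\le C(R_\tau+4^{-i}N).$$

Now let $z=\Gamma r^i\ne0$ and $z_l=z|_{E_l}$. Take a path which reaches the last nonempty $E_l$. Choose $\omega_l$ with $\langle\omega_l,z_l\rangle\ge\|z_l\|_2/2$, and let $\rho_l$ be $\|z_l\|_2/\|z\|_2$ rounded up. Then
$$\sum_l\rho_l^2\le4,\qquad\sum_l\rho_l\langle\omega_l,z_l\rangle\ge\|z\|_2/2.$$
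Lemma \ref{lem:merge} with $W=2$ and with $\tau+i$ in place of $\tau$, followed by a union bound over $i$, proves \eqref{eq:step1}. The same estimate holds for $\Gamma'$.

\emph{Step 2.} Let $i_0\ge0$ be least with $2^{-i_0}\sqrt N\le\sqrt{R_\tau}$, and put $w^i=y^{i+1}-y^i=r^i-r^{i+1}$. Since $r^0=v$,
\begin{equation}\label{eq:tele}
\langle\Gamma v,\Gamma'v\rangle=\sum_{i<i_0}\bigl(\langle\Gamma w^i,\Gamma'r^i\rangle+\langle\Gamma r^{i+1},\Gamma'w^i\rangle\bigr)+\langle\Gamma r^{i_0},\Gamma'r^{i_0}\rangle.
\end{equation}
By Step 1, the last term is at most $CR_\tau$ in absolute value.

Fix $i<i_0$ and condition on a value of $\Gamma'$ which satisfies \eqref{eq:step1}. Then $\|\Gamma'w^i\|_2\le W:=C2^{-i}\sqrt N$ for all $x\in T$. Consider the paths with steps
$$(E_l,\ (\Gamma'w^i)|_{E_l},\ y^{i+1}|_{E_l},\ 30\eta_{l+i+1}).$$
The first $l$ steps are determined by the words $0,\dots,l+i+1$. We apply Lemma \ref{lem:merge} to $\Gamma$ and to $-\Gamma$, with $\tau+i$ in place of $\tau$. Outside an event of probability $2e^{-\tau-i}$ we obtain
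$$\sup_{x\in T}|\langle\Gamma r^{i+1},\Gamma'w^i\rangle|\le C2^{-i}\sqrt{NR_\tau}.$$
The terms $\langle\Gamma w^i,\Gamma'r^i\rangle$ obey the same bound. For them we interchange $\Gamma$ and $\Gamma'$ and use the centres $y^i$ and the radii $30\eta_{l+i}$.

Thus, with probability at least $1-Ce^{-\tau}$, the absolute value of \eqref{eq:tele} is at most $C(\sqrt{NR_\tau}+R_\tau)$ for all $x\in T$. Since $s\le CR$, integration over $\tau$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RIP}]
For $j\in\Z$ let $Y_j(x)=\sum_{t\in\Z_d}a_{t-j}x_t$. For a finitely supported $w:\Z\to\R$ put
$$\Delta(w)=\E\sup_{x\in T}\Bigl|\sum_jw_j\bigl(Y_j(x)^2-\|x\|_2^2\bigr)\Bigr|.$$
This is a translation invariant seminorm, and we have to estimate $\Delta(1_{[0,k)})$.

\emph{Step 1.} Let $m\le k$ and $3m-2\le d$. Let $I,J\subset\Z$ be intervals with at most $m$ elements. We claim that
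\begin{equation}\label{eq:window}
\Delta(w)\le C(\sqrt{mQ}+Q)\qquad\text{for }w=\frac1m\,1_I*1_J.
\end{equation}
We may assume that $w$ is supported in $[0,2m-2]$. The sum in $\Delta(w)$ has the form $a^TA_xa-\tr A_x$ with a symmetric matrix $A_x$. Standard decoupling gives
\begin{equation}\label{eq:dec}
\Delta(w)\le C\,\E\sup_{x\in T}|\gamma^TA_x\gamma'|
\end{equation}
with independent standard Gaussian vectors $\gamma,\gamma'$. We recall the argument. Let $a'$ be an independent copy of $a$. In the normal case,
$$a^TAa-\tr A=\E_{a'}(a+a')^TA(a-a'),$$
and $a+a'$, $a-a'$ are independent. In the Bernoulli case, $a^TAa-\tr A$ is four times the average over all $\Lambda\subset\Z_d$ of $\sum_{u\in\Lambda,u'\notin\Lambda}A_{uu'}a_ua_{u'}$. As a process in $A$, each of these sums has the law of a conditional expectation of $a^TAa'$. Moreover, $a$ has the law of $\sqrt{\pi/2}\,\E(\gamma\,|\operatorname{sign}\gamma)$. Jensen's inequality yields \eqref{eq:dec} in both cases.

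Cut $\Z_d$ into $B=\lceil d/m\rceil$ intervals of length $m$, the last one possibly shorter. In \eqref{eq:dec}, the columns of one interval involve only a window of at most $3m-2\le d$ consecutive variables $\gamma_u$. Each window meets a bounded number of the others. So the intervals split into a bounded number of groups with pairwise disjoint windows. We split $x$ accordingly in both factors.

Put $N=3m$. It now suffices to bound $\E\sup_{x,x'\in T}|\sum_{j\in\Z_N}w_jZ_jZ'_j|$, where $T\subset\R^{BN}$,
$$Z_j=\sum_{b=1}^B\sum_{t\in\Z_N}\gamma_b(t-j)x_b(t),\qquad Z'_j=\sum_{b=1}^B\sum_{t\in\Z_N}\gamma'_b(t-j)x'_b(t),$$
and all $\gamma_b,\gamma_b'$ are independent standard Gaussian vectors indexed by $\Z_N$. By Jensen's inequality we may add independent standard Gaussian imaginary parts to these vectors. With $e(u)=\exp(2\pi\mathrm iu/N)$ we then have
$$\gamma_b(u)=N^{-1/2}\sum_{\xi\in\Z_N}G_{b,\xi}\,e(u\xi),$$
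where the real and imaginary parts of all $G_{b,\xi}$ are independent standard normal variables. The same applies to $\gamma'_b$.

By the Cauchy-Schwarz inequality and Parseval's identity, $w_j=\sum_\zeta\hat w_\zeta e(j\zeta)$ on $\Z_N$ with $\sum_\zeta|\hat w_\zeta|\le1$. Put $\hat x_b(\xi)=\sum_tx_b(t)e(t\xi)$. For each $\zeta$,
$$\sum_je(j\zeta)Z_jZ'_j=\sum_\xi\Bigl(\sum_bG_{b,\xi}\,\hat x_b(\xi)\Bigr)\Bigl(\sum_bG'_{b,\zeta-\xi}\,\hat x'_b(\zeta-\xi)\Bigr).$$
Separating real and imaginary parts, we get 16 sums of the type in Lemma \ref{lem:chaos}. The matrices are $(\cos(2\pi t\xi/N))$ and $(\sin(2\pi t\xi/N))$, up to the order of their rows. Since $BN\le6d$ and $N\le3k$, we have $R\le CQ$. This proves \eqref{eq:window}.

\emph{Step 2.} Put $\Delta_h=\Delta(1_{[0,h)})$, so that $\Delta_0=0$. We show by induction that
$$\Delta_h\le C_0(\sqrt{hQ}+Q),\qquad1\le h\le k.$$
Let $m=\lceil h/64\rceil$. Then $3m-2\le d$.

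Suppose that $h\le64Q$. The function $w=\frac1m1_{[0,h+m)}*1_{(-m,0]}$ dominates $1_{[0,h)}$ and has sum at most $2h$. It is a sum of at most 65 functions as in \eqref{eq:window}. Hence $\Delta_h\le\Delta(w)+3h\le CQ$.

Suppose that $h>64Q$. The function $w=\frac1m1_{[0,h)}*1_{[0,m)}$ is a sum of at most 64 functions as in \eqref{eq:window}, and
$$1_{[0,h)}-w=\frac1m\sum_{u=0}^{m-1}\bigl(1_{[0,u)}-1_{[h,h+u)}\bigr).$$
Here $u<h/64$. The induction hypothesis gives
$$\Delta_h\le C\sqrt{hQ}+2C_0\bigl(\tfrac18\sqrt{hQ}+Q\bigr)\le(C+C_0/2)\sqrt{hQ}.$$
This closes the induction if $C_0$ is large enough.
\end{proof}

\section{Lower bounds}

Let $\mathcal S$ be a family of subsets of $\Z_d$. We consider the event
\begin{equation}\label{eq:event}
\bigl|\|M_{a,k}x\|_2^2-k\bigr|\le2\eps k\quad\text{for all unit }x\in\C^d\text{ supported in a member of }\mathcal S.
\end{equation}
To show that it is unlikely, we give $a$ a small random bias which cannot be detected. This is the usual second moment method of hypothesis testing.

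\begin{lem}\label{lem:plant}
Let $s\le k$ and $\beta\le1$, and suppose that \eqref{eq:event} has probability at least $2/3$. Let $\mu$ be a random vector with finitely many values in $[-\beta,\beta]^d$, and suppose that $\E\,e^{\langle\mu,\mu'\rangle}\le1.1$ for an independent copy $\mu'$. Suppose that for each value of $\mu$ some unit vector $x\in\C^d$, supported on at most $s$ points of a member of $\mathcal S$, satisfies $\|M_{\mu,k}x\|_2^2\ge A$. Then
$$A\le4\eps k+2\beta^2k+C\sqrt{sk}.$$
\end{lem}

\begin{proof}
We define a new law for $a$. First draw $\mu$. Then draw independent $a_u$ with means $\mu_u$, which are $\pm1$-valued in the Bernoulli case and normal with variance $1$ in the normal case. Let $\psi$ be the density of this law with respect to the original one. Then $\E\psi^2$ equals $\E\prod_u(1+\mu_u\mu'_u)$ or $\E\,e^{\langle\mu,\mu'\rangle}$, respectively, and so it is at most $1.1$. The total variation distance of the two laws is thus at most $\frac12\sqrt{0.1}<\frac16$. Hence, for some value of $\mu$, the event \eqref{eq:event} has conditional probability greater than $1/2$.

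Fix this $\mu$ and its vector $x$. Write $a=\mu+\nu$ and $M_{a,k}x=Va$. Then $\|V\|\le\|x\|_1\le\sqrt s$ and $\|V\|_{S_2}^2=k$. The $\nu_u$ are independent and centred, with variances in $[1-\beta^2,1]$ and bounded fourth moments. We have
$$\|Va\|_2^2=\|V\mu\|_2^2+2\operatorname{Re}\langle V\mu,V\nu\rangle+\|V\nu\|_2^2.$$
The second term is centred and has standard deviation at most $2\sqrt s\,\|V\mu\|_2$. The third has mean at least $(1-\beta^2)k$ and standard deviation at most $C\|V^*V\|_{S_2}\le C\sqrt{sk}$. By Chebyshev's inequality and $s\le k$, with probability at least $3/4$,
$$\|Va\|_2^2\ge\tfrac12\|V\mu\|_2^2+(1-\beta^2)k-C\sqrt{sk}.$$
This event meets \eqref{eq:event}, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,{\rm(ii)}]
Put $s_0=\lfloor\frac1{10}\log n\rfloor$. Let $\mathcal S$ consist of at most $\sqrt n$ sets with at most $s_0$ elements each. For each of them take a $\frac14$-net of the real unit vectors supported there, together with all sign changes of its points. Add the origin. The resulting set has at most $1+18^{s_0}\sqrt n\le n$ points and is invariant under every $D_\varkappa$. The norm of a real symmetric matrix is at most twice the maximum modulus of its quadratic form on a $\frac14$-net. Therefore \eqref{eq:event} has probability at least $2/3$ for every such $\mathcal S$. This is all we shall use.

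Any $k+1$ columns are linearly dependent, and $2\eps<1$. Hence $k\ge\min\{s_0,d\}$, and in particular $k$ is large.

\emph{The first term.} Let $s=\min\{s_0,\lfloor k/2\rfloor\}$ and let $h$ be the largest multiple of $2s$ with $h\le k$. Then $h\ge k/2$. Take $r=\min\{\lfloor d/h\rfloor,\lfloor\sqrt n\rfloor\}$ intervals $[\rho h,(\rho+1)h)$, $0\le\rho<r$, and cut each into pieces of length $2s$. Let $\mathcal S$ consist of the sets $S_\rho$ of the last $s$ points of these intervals.

Choose $\rho$ and an integer $\zeta\in[1,s/2)$ uniformly at random. The number $m$ of such pairs lies between $rs/3$ and $rs$. Take independent random signs $\sigma_b$. Put
$$\mu_u=\beta\sigma_b\cos(2\pi\zeta u/s),\qquad\beta^4=\frac{2\log m}{sk},$$
on the $b$-th piece of the $\rho$-th interval, and $\mu_u=0$ elsewhere. Since $k\ge\min\{s_0,d\}$, we have $\log m\le Ck$, and so $\beta\le1$.

If $(\rho,\zeta)\ne(\rho',\zeta')$, then $\langle\mu,\mu'\rangle=0$. Otherwise $\langle\mu,\mu'\rangle=\beta^2s\sum_b\sigma_b\sigma'_b$, with $h/(2s)$ summands. Thus
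$$\E\,e^{\langle\mu,\mu'\rangle}\le1+m^{-1}\exp(\beta^4sh/4)\le1+m^{-1/2}\le1.1.$$

Let $x_t=s^{-1/2}\exp(2\pi\mathrm i\zeta t/s)$ on $S_\rho$ and $x_t=0$ elsewhere. For at least $h/2$ values of $j\in[0,k)$ the set $S_\rho-j$ lies in a single piece of the $\rho$-th interval, and then $|(M_{\mu,k}x)_j|^2=\beta^2s/4$. Lemma \ref{lem:plant} applies with
$$A=\beta^2sk/16=\sqrt{2sk\log m}/16.$$
As $s$ and $m$ are large, the terms $2\beta^2k$ and $C\sqrt{sk}$ can be absorbed. We obtain
\begin{equation}\label{eq:low1}
k\ge c\,\eps^{-2}s\log m.
\end{equation}
This excludes $s=\lfloor k/2\rfloor$, so $s=s_0$. Also $m\ge c\min\{\sqrt n,ds_0/k\}$. If $k\le s_0\sqrt d$, then \eqref{eq:low1} gives
$$k\ge c\,\eps^{-2}\log n\log\min\{n,d\}.$$
If $k>s_0\sqrt d$, the same follows from $\eps\ge d^{-1/5}$.

\emph{The second term.} If $k\ge\log^2n$, then the geometric mean with \eqref{eq:low1} gives $k\ge c\,\eps^{-1}\log^{3/2}n$, which suffices. So let $s_0\le k\le\log^2n$. We now put
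$$h=\lfloor k/2\rfloor,\qquad r=\lfloor\tfrac14\log\log h\rfloor,\qquad s=\min\bigl\{s_0,\lfloor h/\sqrt{\log h}\rfloor\bigr\}.$$
Fix $r$ disjoint sets of integers in $[1,h/2)$, each with at least $h/(3r)$ elements. Choose $\zeta_l$ uniformly from the $l$-th set, independently for $l=1,\dots,r$. Put
$$\mu_u=\alpha\sum_{l=1}^r\cos(2\pi\zeta_lu/h)\quad\text{for }-h\le u<h,\qquad\alpha^2=\frac{\log h}{2h},$$
and $\mu_u=0$ elsewhere. We may take $\beta=\alpha r\le1$. Since $\langle\mu,\mu'\rangle=\alpha^2h\,|\{l:\zeta_l=\zeta'_l\}|$,
$$\E\,e^{\langle\mu,\mu'\rangle}\le(1+3r/\sqrt h)^r\le1.1.$$

We have $6^r\le\sqrt{\log h}$. By the pigeonhole principle there is a set $S\subset[0,h)$ of $s$ points on which each function $t\mapsto\exp(2\pi\mathrm i\zeta_lt/h)$ stays in an arc of length $\pi/3$. Let $\mathcal S$ contain one such set for each choice of $\zeta_1,\dots,\zeta_r$. Then $|\mathcal S|\le h^r\le\sqrt n$.

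Let $x=s^{-1/2}1_S$. The numbers $z_l=\sum_tx_t\exp(2\pi\mathrm i\zeta_lt/h)$ satisfy $|z_l|^2\ge3s/4$, and
$$(M_{\mu,k}x)_j=\alpha\sum_l\operatorname{Re}\bigl(z_l\exp(-2\pi\mathrm i\zeta_lj/h)\bigr),\qquad0\le j<h.$$
By orthogonality,
$$\|M_{\mu,k}x\|_2^2\ge\frac{\alpha^2h}2\sum_l|z_l|^2\ge A:=\frac3{16}\,rs\log h.$$
Moreover, $2\beta^2k\le4r^2\log h\le A/2$, and $\sqrt{sk}\le C\eps k$ by \eqref{eq:low1}. Lemma \ref{lem:plant} therefore gives
$$rs\log h\le C\eps k.$$
This excludes $s=\lfloor h/\sqrt{\log h}\rfloor$, so $s=s_0$. As $h\ge s_0/3$, we conclude that
$$\eps k\ge c\log n\cdot\log\log n\cdot\log\log\log n.\qedhere$$
\end{proof}

\begin{rem}\label{rem:final}
(i) Fix $\delta\in(0,\frac12)$ and let $s\le d$ be large. The number of rows which $k^{-1/2}M_{a,k}$ needs for the restricted isometry property of order $s$ and level $\delta$, with probability $2/3$, has the order
$$s(\log d+\log s\cdot\log\log s).$$
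Sufficiency follows from Theorem \ref{thm:RIP} as in Section 2. Conversely, the property implies \eqref{eq:event} with $\eps=\delta/2$ for every family of sets of size at most $s$. The proof above with $s_0=s$ gives $k\ge cs(\min\{s,\log d\}+\log s\log\log s)$. For $s<\log d$ we also use the bound $k\ge cs\log(d/s)$, which holds for every matrix with this property, cf.\ \cite[Chapter 10]{FR}.

(ii) The upper bounds also hold for $k\times d$ Toeplitz matrices with independent diagonals. Such a matrix consists of the first $d$ columns of a partial circulant matrix with $d+k$ columns.

(iii) We have not determined the dependence on $\eps$ in the whole range. Let $\eps\ge\min\{n,d\}^{-1/5}$. The two parts of Theorem \ref{thm:main} agree up to an absolute constant if $n\le d$, and also if
$$\log\frac{\log n}\eps\cdot\log\frac{\log\log n}\eps\le C\log d.$$
In the remaining cases with $\log n\le d$ they differ by at most a factor $C\log(\eps^{-1}\log\log n)$. For $\log n>d$ no $k\le d$ works, by part (ii) of the theorem. We expect that the lower bound gives the true order, but we have not proved this.
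\end{rem}

\end{document}
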